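\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\sys}{\mathrm{sys}}

\begin{document}

\title{Counting Reciprocal Geodesics In Moduli Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Sarnak counted the closed geodesics on the modular surface that are reciprocal, that is, equal to their own reverse. We solve this counting problem in every moduli space of Riemann surfaces. The number of reciprocal closed Teichm\"uller geodesics of length at most $R$ is asymptotic to an explicit constant times $e^{\frac{h}{2}R}$, where $h$ is the real dimension of moduli space. For closed surfaces of genus at least three we show that the constant is rational, and that the same formula counts the pseudo-Anosov conjugacy classes with vanishing stable commutator length.
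\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
A closed geodesic in an orbifold is called \emph{reciprocal} if reversing its direction gives the same geodesic. It runs between two orbifold points and turns around at each of them. On the modular surface these geodesics correspond to the primitive hyperbolic elements of $\mathrm{PSL}_2(\mathbb Z)$ that are conjugate to their inverses, and they were counted by Sarnak.

\begin{theorem}[Sarnak \cite{Sar}]\label{Sarnak}
The number of reciprocal geodesics on the modular surface with trace at most $x$ is asymptotic to $\frac{3}{8}x$.
\end{theorem}

Bourgain and Kontorovich \cite{BK} studied the low-lying ones. Erlandsson and Souto \cite{ES} extended Theorem \ref{Sarnak} to all lattices in $\mathrm{PSL}_2(\mathbb R)$ with $2$-torsion, and Parkkonen and Paulin \cite{PP} extended it to negatively curved spaces.

The modular surface is also the first example of a moduli space of Riemann surfaces. With the Teichm\"uller metric, the moduli spaces of higher dimension are neither Riemannian nor negatively curved, so the results above do not apply to them. Their closed geodesics nevertheless satisfy a prime geodesic theorem.

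\begin{theorem}[Eskin and Mirzakhani \cite{EM}]
The number of closed Teichm\"uller geodesics of length at most $R$ in the moduli space of genus $g\ge2$ is asymptotic to $e^{hR}/hR$, where $h=6g-6$.
\end{theorem}

This raises the problem of counting the reciprocal ones. They have an algebraic meaning. A pseudo-Anosov mapping class gives a reciprocal geodesic exactly when one of its powers is conjugate to its own inverse. By Calegari and Fujiwara \cite{CF}, this happens exactly when its stable commutator length is zero. So the problem asks how many pseudo-Anosov classes are invisible to all homogeneous quasimorphisms.

To our knowledge even the exponential growth rate of this count has not been determined before. The closest results in Teichm\"uller space concern orbit points in a ball. Dowdall and Masur \cite{DM} showed that the orbit points coming from finite order elements have growth rate $\frac h2$, and Honaryar \cite{Hon} counted those coming from one pseudo-Anosov conjugacy class. A count of closed geodesics has no base point, and the two turning points of a reciprocal geodesic can both be far out in the thin part.

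\subsection{Statement of Main Results}
Let $S=S_{g,n}$ be an oriented surface of genus $g$ with $n$ punctures and $h=6g-6+2n>0$. Let $\T$ be its Teichm\"uller space, and let $\Gamma$ be the quotient of the mapping class group $\Mod(S)$ by the finite kernel of its action on $\T$. Mapping classes preserve orientation and may permute the punctures. For closed surfaces of genus $g\geq3$ we have $\Gamma=\Mod_g$. We write $f(R)\sim f'(R)$ if the ratio tends to $1$.

An \emph{axis} is a Teichm\"uller geodesic line on which some element of $\Gamma$ acts by a nontrivial translation. A \emph{closed geodesic} is the $\Gamma$-orbit of an axis, and its length is the least such translation. It is \emph{reciprocal} if some element of $\Gamma$ preserves the axis and reverses its direction. Let $N(R)$ be the number of reciprocal closed geodesics of length at most $R$.

Let $\mu$ be the Thurston measure on the space $\ML$ of measured laminations, and let $i(\cdot,\cdot)$ be the intersection number. For an involution $\sigma\in\Gamma$, meaning an element of order two, let $C_\sigma$ be its centralizer and put
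\begin{align*}
b_\sigma=\mu\big(\{\lambda\in\ML \mid i(\lambda,\sigma\lambda)\le1\}/C_\sigma\big).
\end{align*}
The right side is the measure of a fundamental domain, see Section \ref{fixed sets}. Finally, let $\kappa>0$ be the constant of the Rafi--Souto counting theorem, recalled as Theorem \ref{RS} below.

\begin{theorem}\label{main}
For every $S_{g,n}$ with $h>0$, the numbers $b_\sigma$ are positive and finite, and
\begin{align*}
N(R)\sim C_S\, e^{\frac h2R},\qquad C_S=\frac{\kappa}{2}\Big(\sum_{\sigma}b_\sigma\Big)^2 .
\end{align*}
Here $\sigma$ runs over the finite, nonempty set of conjugacy classes of involutions in $\Gamma$.
\end{theorem}

\begin{corollary}\label{main corollary}
Let $S$ be closed of genus $g\ge3$. Consider the pseudo-Anosov conjugacy classes in $\Mod_g$ with stretch factor at most $e^R$. For each of the following properties, the number of classes that have it is asymptotic to $C_S\,e^{(3g-3)R}$:
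\begin{enumerate}
\item being a product of two involutions,
\item being conjugate to the inverse,
\item having zero stable commutator length.
\end{enumerate}
\end{corollary}

Theorem \ref{main} comes from a finer statement, which records the two involutions and the two turning points. Let $\T^\sigma$ be the fixed set of $\sigma$. In Section \ref{fixed sets} we define a natural measure $\beta_\sigma$ of total mass $b_\sigma$ on $\T^\sigma/C_\sigma$.

\begin{theorem}\label{pairs}
Let $\sigma,\tau\in\Gamma$ be involutions. Consider the ordered pairs $(\sigma',\tau')$, up to simultaneous conjugation, in which $\sigma'$ is conjugate to $\sigma$, $\tau'$ is conjugate to $\tau$, and $\tau'\sigma'$ is pseudo-Anosov with stretch factor at most $e^R$. Their number is asymptotic to
\begin{align*}
\kappa\, b_\sigma b_\tau\, e^{\frac h2R}.
\end{align*}
Moreover, the points fixed by $\sigma'$ and by $\tau'$ on the axis of $\tau'\sigma'$ jointly equidistribute in $\T^\sigma/C_\sigma\times\T^\tau/C_\tau$ with respect to $(\beta_\sigma\times\beta_\tau)/b_\sigma b_\tau$.
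\end{theorem}

For the once-punctured torus our formula gives Sarnak's constant $\frac38$, see Example \ref{torus}. The rationality of that constant persists in higher genus.

\begin{theorem}\label{rational}
If $S$ is closed of genus $g\ge3$, then $b_\sigma\in\mathbb Q\,\pi^{3g-3}$ for every involution $\sigma$, and $C_S$ is a rational number.
\end{theorem}

As in \cite{ES, PP}, we count pairs of involutions through the geodesic segments joining their fixed sets. Two arguments replace negative curvature. First, a typical large mapping class $\gamma$ acts on $\ML$ like a matrix of rank one, built from two independent random laminations $\xi$ and $\eta$. The stretch factor of $\gamma\tau\gamma^{-1}\sigma$ is then close to $i(\xi,\sigma\xi)\,i(\eta,\tau\eta)$, and this gives the main term.

Second, we must show that no mass escapes into the thin part. Eskin, Mirzakhani and Rafi \cite{EMR} bound the number of thin segments, but lose a factor $\Ext(\alpha)^{-1/2}$ for each short curve $\alpha$ at an endpoint. An involution permutes the short curves in orbits of size at most two, and each orbit provides about $\Ext(\alpha)^{-1}$ twists that commute with the involution and barely move the point. These twists are just enough to cancel the loss.

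Two parts of the classical picture are not addressed here.

\begin{question}
Do the reciprocal geodesics themselves, and not only their turning points, equidistribute with respect to the Masur--Veech measure? For Fuchsian lattices the analogous statement is proved in \cite{ES}.
\end{question}

\begin{question}
How many closed geodesics are reversed by an orientation-reversing mapping class? Such a class does not commute with the twist about a curve that it fixes, so our estimate in the thin part does not carry over.
\end{question}

Section \ref{Background} collects the results we use. Section \ref{limit shape} describes the action of a typical large mapping class, and Section \ref{compact} uses this to count pairs of involutions whose turning points lie in compact sets. Section \ref{thin} treats the thin part. Theorems \ref{main} and \ref{pairs} and Corollary \ref{main corollary} are proved in Section \ref{proof main}, and Theorem \ref{rational} in Section \ref{proof rational}.

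\section{Background}\label{Background}
General references are \cite{FM, ESbook}. The letter $C$ denotes positive constants that may change from line to line. They depend only on $S$ and on data that have been fixed.

\subsection{Teichm\"uller space}
Let $d$ be the Teichm\"uller distance, normalized as half the logarithm of the least dilatation, and let $B_r(X)$ be the closed ball of radius $r$. Fix a base point $X_0\in\T$. Curves are simple, essential and not peripheral. Extremal length satisfies \cite{Ker80, GM}
\begin{align}\label{ext}
\Ext_Y(\alpha)\le e^{2d(X,Y)}\,\Ext_X(\alpha),\qquad i(\alpha,\beta)^2\le \Ext_X(\alpha)\,\Ext_X(\beta).
\end{align}
For curves of bounded hyperbolic length, the extremal and hyperbolic lengths are comparable \cite{Maskit}. Put $\sys(X)=\min_\alpha\Ext_X(\alpha)$. By Mumford's criterion, $\Gamma$ acts cocompactly on $\{\sys\ge\epsilon\}$ for every $\epsilon>0$.

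The action of $\Gamma$ on $\T$ is properly discontinuous. Point stabilizers have order at most some $M=M(S)$, and there are finitely many conjugacy classes of finite subgroups. An element $\psi$ translates a geodesic line if and only if it is pseudo-Anosov \cite{Bers}. The line is unique, and the translation length $\ell(\psi)$ is the logarithm of the stretch factor. These lengths are bounded below by some $\ell_0=\ell_0(S)>0$.

\subsection{Measured laminations}
The group $\Gamma$ acts faithfully and piecewise linearly on $\ML$. We normalize $\mu$ as the scaling limit of the counting measure on integral multicurves. Fix curves $c_1,\dots,c_k$ that fill $S$, regard $c=c_1+\dots+c_k$ as a geodesic current, and put
\begin{align*}
|\lambda|=i(c,\lambda),\qquad P=\{\lambda\in\ML\mid |\lambda|=1\},\qquad \|\gamma\|=i(c,\gamma c)=\|\gamma^{-1}\|.
\end{align*}
The set $P$ is compact. In polar coordinates $\lambda=t\xi$, with $t>0$ and $\xi\in P$, we have $d\mu=ht^{h-1}\,dt\,dm(\xi)$ for a finite measure $m$ on $P$.

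Call $\xi\neq0$ \emph{generic} if every $\lambda$ with $i(\lambda,\xi)=0$ is a multiple of $\xi$. Almost every lamination is maximal and uniquely ergodic \cite{Mas82, Veech}, hence generic. The action of $\Gamma$ on $(\ML,\mu)$ is ergodic \cite{Mas85}.

Two laminations \emph{fill} if every nonzero lamination intersects at least one of them. Taking horizontal and vertical foliations is a homeomorphism from the bundle of nonzero quadratic differentials over $\T$ onto the open set of filling pairs \cite{GM}. We write $q(\lambda,\lambda')$ for its inverse. The area of $q(\lambda,\lambda')$ is $i(\lambda,\lambda')$.

\subsection{Fixed sets}\label{fixed sets}
A finite subgroup $K\le\Gamma$ has a nonempty fixed set $\T^K$ \cite{Ker83}. Let $S_K$ be the quotient of $S$ by the preimage of $K$ in $\Mod(S)$, punctured also at the branch points. Lifting identifies $\T(S_K)$ isometrically with $\T^K$. The normalizer of $K$ acts on $\T(S_K)$ through mapping classes of $S_K$, and a finite index subgroup of $\Mod(S_K)$ lifts to the normalizer. If $K$ is nontrivial, then $\T^K$ is a proper complex submanifold, so its real dimension is at most $h-2$.

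For an involution $\sigma$ put
\begin{align*}
I_\sigma(\lambda)=i(\lambda,\sigma\lambda),\qquad U_\sigma=\{\lambda\in\ML\mid \lambda \text{ and } \sigma\lambda \text{ fill}\}.
\end{align*}
For $\lambda\in U_\sigma$, let $p_\sigma(\lambda)\in\T$ be the surface that carries $q=q(\lambda,\sigma\lambda)$. Since $\sigma$ exchanges the two foliations, it sends $q$ to $-q$. Thus $p_\sigma(\lambda)\in\T^\sigma$. The map $p_\sigma$ is continuous, invariant under scaling and $C_\sigma$-equivariant.

\begin{lemma}\label{full measure}
The open cone $U_\sigma$ has full measure. The action of $C_\sigma$ on it is properly discontinuous, and free almost everywhere.
\end{lemma}
\begin{proof}
Let $a\neq1$ have finite order and fix $X\in\T$. The Hubbard--Masur homeomorphism \cite{HM} identifies the fixed set of $a$ in $\ML$ with a proper linear subspace of the space of quadratic differentials on $X$. So this fixed set has empty interior. It is piecewise linear, and therefore null.

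A generic $\lambda$ with $I_\sigma(\lambda)>0$ lies in $U_\sigma$. If $\lambda$ is generic and $I_\sigma(\lambda)=0$, then $\sigma\lambda$ is a multiple of $\lambda$, so $\sigma\lambda=\lambda$. This proves the first claim. Proper discontinuity follows from the equivariance of $p_\sigma$. In particular stabilizers are finite, and so almost every stabilizer is trivial.
\end{proof}

This gives a meaning to $b_\sigma\in(0,\infty]$. Let $\beta_\sigma$ be the image under $p_\sigma$ of the measure $\mu$ on $\{I_\sigma\le1\}/C_\sigma$. For a function $f\ge0$ on $\T^\sigma$ we also write
\begin{align}\label{b of f}
b_\sigma(f)=\int_{\{I_\sigma\le1\}}f(p_\sigma\lambda)\,d\mu(\lambda)=\int_P f(p_\sigma\xi)\,I_\sigma(\xi)^{-h/2}\,dm(\xi).
\end{align}

\subsection{Counting mapping classes}
We use two counting theorems. The first builds on work of Mirzakhani \cite{Mir08a}, see also \cite{ESbook}.

\begin{theorem}[Rafi and Souto {\cite[Theorem 1.2]{RS}}]\label{RS}
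There is a constant $\kappa>0$, depending only on $S$, such that
\begin{align*}
\lim_{L\to\infty}\frac1{L^h}\sum_{\gamma\in\Gamma}\delta_{\frac1L\gamma c}=\kappa\, m(P)\,\mu
\end{align*}
in the weak-$*$ topology for Radon measures on the space of geodesic currents.
\end{theorem}

They also identify the constant. Up to a rational factor, $1/\kappa$ is the Weil--Petersson integral over moduli space of the function $X\mapsto\mu(\{\lambda\mid\ell_X(\lambda)\le1\})$, where $\ell_X$ is hyperbolic length. The factor accounts for the kernel of $\Mod(S)\to\Gamma$ and for the normalization of $\mu$ \cite{MT}.

By \eqref{ext} we have
\begin{align}\label{norm and distance}
\|\gamma\|\le Ce^{d(X_0,\gamma X_0)}.
\end{align}
The currents $\frac1L\gamma c$ with $\|\gamma\|\le L$ are sums of $k$ laminations of norm at most $1$, so they lie in a fixed compact set. Hence Theorem \ref{RS} gives
\begin{align}\label{lattice bound}
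\#\{\gamma\in\Gamma\mid d(X_0,\gamma X_0)\le T\}\le Ce^{hT}\qquad(T\ge0).
\end{align}

For the second theorem, fix the small constant $\epsilon_0<1$ of \cite{EMR}. Call a curve $\alpha$ \emph{short} on $X$ if $\Ext_X(\alpha)\le\epsilon_0$, and put
\begin{align*}
G(X)=1+\prod_{\alpha\text{ short on }X}\Ext_X(\alpha)^{-1/2}.
\end{align*}

\begin{theorem}[Eskin, Mirzakhani and Rafi {\cite[Theorem 1.7]{EMR}}]\label{EMR}
There is $\epsilon\in(0,1)$ such that for every $r>0$ there is $C$ with the following property. Let $X,Y\in\T$ and $T\ge0$. Consider the elements $\gamma\in\Gamma$ for which some geodesic segment of length at most $T$, contained in $\{\sys\le\epsilon\}$, joins $B_r(X)$ to $B_r(\gamma Y)$. Their number is at most
\begin{align*}
C\,G(X)\,G(Y)\,e^{(h-\frac34)T}.
\end{align*}
\end{theorem}

This is the case $j=\theta=1$, $\delta=\frac14$ of the cited theorem, summed over the finitely many strata. That theorem is stated for large $T$, for orbit points of the pure mapping class group, and for one particular radius $r_0$. The first two differences only affect $C$. The same holds for the third, because $G$ varies by a bounded factor on balls of radius $r$, and each such ball is covered by a bounded number of balls of radius $r_0$. Indeed, the Bers embedding shows that balls of a small fixed radius are uniformly bi-Lipschitz to subsets of $h$-dimensional normed spaces, and $\T$ is a geodesic space.

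We keep this value of $\epsilon$ for the rest of the paper.

\section{The action of a typical mapping class}\label{limit shape}
Theorem \ref{RS} describes the distribution of $\gamma c$. In this section we upgrade it to the joint distribution of $\gamma$ and $\gamma^{-1}$. The result is a version, for the action on $\ML$, of the two-sided equidistribution theorems of Roblin \cite{Rob} and of Athreya, Bufetov, Eskin and Mirzakhani \cite{ABEM}. Related asymptotics for intersection numbers appear in \cite{AH}. The use of ergodicity to identify a limit measure goes back to Mirzakhani \cite{Mir08a}.

A \emph{form} is a continuous function $\Phi\colon\ML\times\ML\to[0,\infty)$ that is homogeneous of degree one in each variable. We give forms the topology of uniform convergence on $P\times P$, and put $\|\Phi\|=\sum_{j,l}\Phi(c_j,c_l)$. The two examples we need are
\begin{align*}
\Phi_\gamma(\alpha,\beta)=i(\alpha,\gamma\beta),\qquad (\xi\otimes\eta)(\alpha,\beta)=i(\alpha,\xi)\,i(\eta,\beta).
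\end{align*}
Let $\F$ be the closure of $\{t\Phi_\gamma\mid t>0,\ \gamma\in\Gamma\}$.

\begin{lemma}\label{forms}
The sets $\{\Phi\in\F\mid\|\Phi\|\le A\}$ are compact. For each $\Phi\in\F$ there are unique maps $\Phi^\pm\colon\ML\to\ML$ with
\begin{align*}
\Phi(\alpha,\beta)=i(\alpha,\Phi^+\beta)=i(\Phi^-\alpha,\beta),
\end{align*}
and the maps $(\Phi,\beta)\mapsto\Phi^\pm\beta$ are continuous.
\end{lemma}
\begin{proof}
We have $(t\Phi_\gamma)^\pm=t\gamma^{\pm1}$. Compactness of $P$ gives $i(\alpha,\beta)\le C|\alpha||\beta|$, and so
\begin{align*}
|\gamma\beta|=\sum_j i(\gamma^{-1}c_j,\beta)\le C\|\gamma\||\beta| .
\end{align*}
The same bound holds for $\gamma^{-1}$. Thus, when $t\|\gamma\|$ is bounded, the laminations $t\gamma^{\pm1}\beta$ with $\beta\in P$ stay in a compact set. Since $i$ is uniformly continuous on compact sets, the forms $t\Phi_\gamma$ are then bounded and equicontinuous on $P\times P$. The first claim follows from the Arzel\`a--Ascoli theorem.

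A bounded sequence in $\ML$ converges as soon as its intersection numbers with all laminations converge. Apply this to $t_n\gamma_n^{\pm1}\beta$, where $t_n\Phi_{\gamma_n}\to\Phi$. We obtain $\Phi^\pm\beta$, together with the bound $|\Phi^\pm\beta|\le C\|\Phi\||\beta|$. The same criterion now gives continuity.
\end{proof}

Let $\nu$ be the image of the measure $ht^{h-1}\,dt\,dm(\xi)\,dm(\eta)$ on $(0,\infty)\times P\times P$ under the injective map $(t,\xi,\eta)\mapsto t\,\xi\otimes\eta$.

\begin{proposition}\label{equidistribution}
The measure $\nu$ is carried by $\F$, and as $L\to\infty$ the measures
\begin{align*}
\nu_L=\frac1{L^h}\sum_{\gamma\in\Gamma}\delta_{\frac1L\Phi_\gamma}
\end{align*}
converge to $\kappa\nu$ in the weak-$*$ topology on $\F$.
\end{proposition}
\begin{proof}
Define a map from $\F$ to geodesic currents by $\Pi(\Phi)=\sum_j\Phi^+c_j$. It is continuous, and it is proper because $i(c,\Pi(\Phi))=\|\Phi\|$. The measures $\Pi_*\nu_L$ are those of Theorem \ref{RS}. Hence the $\nu_L$ are locally uniformly bounded, and every subsequential limit $\nu'$ satisfies
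\begin{align}\label{marginal}
\Pi_*\nu'=\kappa\, m(P)\,\mu .
\end{align}
Each $\nu_L$ is invariant under the action of $\Gamma$ given by $(\gamma\Phi)^+=\gamma\circ\Phi^+$. It is also invariant under exchanging the two variables of a form, which sends $\Phi_\gamma$ to $\Phi_{\gamma^{-1}}$. So $\nu'$ has both invariances. We show that $\nu'=\kappa\nu$.

By \eqref{marginal}, for $\nu'$-almost every $\Phi$ the current $\xi=\Pi(\Phi)$ is a generic lamination. For such $\Phi$ we have
\begin{align*}
|\Phi^-\xi|=\sum_j i(\xi,\Phi^+c_j)=i(\xi,\xi)=0 .
\end{align*}
Thus $i(\xi,\Phi^+\beta)=0$ for all $\beta$, and genericity gives $\Phi^+\beta=f(\beta)\xi$ for some function $f$. Choose $\alpha$ with $i(\alpha,\xi)=1$ and put $\eta=\Phi^-\alpha$. Then $f(\beta)=\Phi(\alpha,\beta)=i(\eta,\beta)$. Also $|\eta|=\sum_jf(c_j)=1$, by the definition of $\xi$. So $\Phi=\xi\otimes\eta$ with $\eta\in P$.

We may therefore view $\nu'$ as a measure on the pairs $(\xi,\eta)\in(\ML\setminus\{0\})\times P$, with $\Gamma$ acting on $\xi$ alone. For a Borel set $A\subset P$, the measure $E\mapsto\nu'(E\times A)$ is $\Gamma$-invariant and is at most $\kappa\, m(P)\mu$. By ergodicity it equals $m'(A)\mu$ for some number $m'(A)$. Hence $\nu'=\mu\times m'$, where $m'$ is a measure on $P$ of mass $\kappa\, m(P)$. In polar coordinates,
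\begin{align*}
d\nu'=ht^{h-1}\,dt\,dm(\xi)\,dm'(\eta).
\end{align*}
Exchanging the variables swaps $\xi$ and $\eta$, so $m\times m'=m'\times m$. This forces $m'=\kappa m$.
\end{proof}

\section{Pairs of involutions with turning points in compact sets}\label{compact}
Fix involutions $\sigma,\tau\in\Gamma$. For $\gamma\in\Gamma$ put
\begin{align*}
\psi_\gamma=(\gamma\tau\gamma^{-1})\,\sigma ,\qquad \PP(T)=\{\gamma\mid \psi_\gamma\text{ is pseudo-Anosov and }\ell(\psi_\gamma)\le2T\}.
\end{align*}
Suppose that $\psi_\gamma$ is pseudo-Anosov. Both $\sigma$ and $\gamma\tau\gamma^{-1}$ conjugate $\psi_\gamma$ to its inverse, so they act on its axis by reflections. Write $X_\gamma$ and $\gamma Y_\gamma$ for their fixed points on the axis. Then
\begin{align*}
X_\gamma\in\T^\sigma,\qquad Y_\gamma\in\T^\tau,\qquad d(X_\gamma,\gamma Y_\gamma)=\tfrac12\ell(\psi_\gamma).
\end{align*}

The group $C_\sigma\times C_\tau$ acts on $\PP(T)$ by $\gamma\mapsto a\gamma b^{-1}$, and this replaces $(X_\gamma,Y_\gamma)$ by $(aX_\gamma,bY_\gamma)$. Its orbits are the double cosets contained in $\PP(T)$. They correspond bijectively to the classes of pairs in Theorem \ref{pairs}, with $R=2T$. The stabilizer of $\gamma$ is isomorphic to $C_\sigma\cap\gamma C_\tau\gamma^{-1}$. This group preserves the axis of $\psi_\gamma$ and fixes both $X_\gamma$ and $\gamma Y_\gamma$, so it fixes the axis pointwise. In particular its order is at most $M$.

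The next lemma reads off all of these data from the limiting form.

\begin{lemma}\label{stretch}
Suppose that $L_n\to\infty$ and $\frac1{L_n}\Phi_{\gamma_n}\to\xi\otimes\eta$, where $\xi,\eta$ are generic and $I_\sigma(\xi)I_\tau(\eta)>0$. Then $\psi_{\gamma_n}$ is pseudo-Anosov for all large $n$, and
\begin{align*}
\frac{e^{\ell(\psi_{\gamma_n})}}{L_n^2}\to I_\sigma(\xi)\,I_\tau(\eta),\qquad X_{\gamma_n}\to p_\sigma(\xi),\qquad Y_{\gamma_n}\to p_\tau(\eta).
\end{align*}
\end{lemma}
\begin{proof}
Write $\psi_n=\psi_{\gamma_n}$. Whenever $\alpha_n\to\alpha$ in $\ML$, Lemma \ref{forms} gives
\begin{align*}
L_n^{-1}\gamma_n\alpha_n\to i(\eta,\alpha)\,\xi,\qquad L_n^{-1}\gamma_n^{-1}\alpha_n\to i(\alpha,\xi)\,\eta .
\end{align*}
Composing these limits, and using $\psi_n^{-1}=\sigma\psi_n\sigma$, we get for each fixed $j\ge1$
\begin{align}
L_n^{-2j}\psi_n^{j}\alpha_n&\to I_\tau(\eta)^jI_\sigma(\xi)^{j-1}\,i(\alpha,\sigma\xi)\,\xi,\label{forward}\\
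L_n^{-2j}\psi_n^{-j}\alpha_n&\to I_\tau(\eta)^jI_\sigma(\xi)^{j-1}\,i(\alpha,\xi)\,\sigma\xi.\label{backward}
\end{align}

There is $j=j(S)$ such that the $j$-th power of any element that is not pseudo-Anosov fixes a curve. Suppose that infinitely many $\psi_n$ are not pseudo-Anosov. Along a subsequence, $\psi_n^j$ then fixes some $\alpha_n\in P$ with $\alpha_n\to\alpha\in P$. The left sides of \eqref{forward} and \eqref{backward} tend to $0$, so $i(\alpha,\sigma\xi)=i(\alpha,\xi)=0$. Thus $\alpha$ is a positive multiple of $\xi$ and $I_\sigma(\xi)=0$, a contradiction.

Now let $\lambda_n\in P$ be the attracting lamination, so that $\psi_n\lambda_n=e^{\ell(\psi_n)}\lambda_n$. The sequence $\psi_n^{-1}\lambda_n$ is bounded. By \eqref{backward} with $j=1$, every accumulation point $\lambda$ of $(\lambda_n)$ satisfies $i(\lambda,\xi)=0$. Hence $\lambda_n\to\xi/|\xi|$, and \eqref{forward} gives the limit of the stretch factors.

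The repelling lamination of $\psi_n$ is $\sigma\lambda_n$. So $p_\sigma(\lambda_n)$ lies on the axis of $\psi_n$, and it is fixed by $\sigma$. Therefore $X_{\gamma_n}=p_\sigma(\lambda_n)\to p_\sigma(\xi)$. The same argument with $(\tau,\sigma,\gamma_n^{-1})$ in place of $(\sigma,\tau,\gamma_n)$ gives $Y_{\gamma_n}\to p_\tau(\eta)$.
\end{proof}

\begin{proposition}\label{compact count}
Let $f_1\ge0$ and $f_2\ge0$ be continuous, compactly supported functions on $\T^\sigma$ and $\T^\tau$. Then
\begin{align*}
\lim_{T\to\infty}e^{-hT}\sum_{\gamma\in\PP(T)}f_1(X_\gamma)f_2(Y_\gamma)=\kappa\, b_\sigma(f_1)\,b_\tau(f_2).
\end{align*}
\end{proposition}
\begin{proof}
Put $L=e^T$. The forms $\frac1L\Phi_\gamma$ are pairwise distinct, so we can define a function on $\F$ by $F_L(\frac1L\Phi_\gamma)=f_1(X_\gamma)f_2(Y_\gamma)$ for $\gamma\in\PP(T)$, and $F_L=0$ elsewhere. We must find the limit of $\int F_L\,d\nu_L$.

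The functions $F_L$ are uniformly bounded. If $F_L(\frac1L\Phi_\gamma)\ne0$, then $X_\gamma$ and $Y_\gamma$ lie in fixed compact sets, so $d(X_0,\gamma X_0)\le T+C$. By \eqref{norm and distance}, all $F_L$ vanish outside the compact set $\F_A=\{\|\Phi\|\le A\}$ once $A$ is large enough. The boundary of $\F_A$ is $\nu$-null. So by Proposition \ref{equidistribution} the finite measures $\nu_L|_{\F_A}$ converge weakly to $\kappa\nu|_{\F_A}$.

Define a function $\nu$-almost everywhere by
\begin{align*}
F(t\,\xi\otimes\eta)=\begin{cases}f_1(p_\sigma\xi)f_2(p_\tau\eta)&\text{if } t^2I_\sigma(\xi)I_\tau(\eta)\le1,\\0&\text{otherwise.}\end{cases}
\end{align*}
For $\nu$-almost every $\Phi=t\,\xi\otimes\eta$, the laminations $\xi,\eta$ are generic and the number $t^2I_\sigma(\xi)I_\tau(\eta)$ is neither $0$ nor $1$. For such $\Phi$, Lemma \ref{stretch} shows that $F_{L_n}(\frac1{L_n}\Phi_{\gamma_n})\to F(\Phi)$ whenever $L_n\to\infty$ and $\frac1{L_n}\Phi_{\gamma_n}\to\Phi$. By Skorokhod's representation theorem and bounded convergence,
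\begin{align*}
\int F_L\,d\nu_L\to\kappa\int_{\F_A}F\,d\nu .
\end{align*}
This holds for all large $A$, so the limit is $\kappa\int F\,d\nu$. Integration in $t$ produces the factor $(I_\sigma(\xi)I_\tau(\eta))^{-h/2}$, and \eqref{b of f} finishes the proof.
\end{proof}

\section{Turning points in the thin part}\label{thin}
We now bound the number of double cosets that Proposition \ref{compact count} does not see. The first two lemmas adapt observations of Eskin and Mirzakhani \cite{EM}.

\begin{lemma}\label{depth}
If $X$ lies on the axis of a pseudo-Anosov element $\psi$, then $\sys(X)\ge e^{-h\ell(\psi)}$.
\end{lemma}
\begin{proof}
Suppose that $\Ext_X(\alpha)<e^{-h\ell(\psi)}$. By \eqref{ext}, the curves $\psi^j\alpha$ with $0\le j\le\frac h2$ have extremal length less than $1$ on $X$, and so they have pairwise intersection number zero. There are at most $\frac h2$ distinct disjoint curves on $S$. So two of them coincide, which is impossible for a pseudo-Anosov element.
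\end{proof}

\begin{lemma}\label{net}
There is $r_1>0$ with the following property. For every involution $\sigma$ and every $D\ge1$ there is a set $\N_\sigma(D)\subset\T^\sigma$ of at most $CD^{h/2}$ points such that each $X\in\T^\sigma$ with $\sys(X)\ge e^{-D}$ is within $r_1$ of $C_\sigma\cdot\N_\sigma(D)$.
\end{lemma}
\begin{proof}
It suffices to treat one $\sigma$ in each conjugacy class. Identify $\T^\sigma$ with $\T(S')$, where $S'=S_{\langle\sigma\rangle}$, and let $X'$ correspond to $X$. An essential annulus in $X'$ lifts with bounded degree to an essential annulus in $X$. So every curve on $X'$ has extremal length at least $e^{-D}/C$.

By Bers' theorem, some $\Mod(S')$-translate of $X'$ has the following Fenchel--Nielsen coordinates with respect to one of finitely many pants decompositions. The lengths lie in $[e^{-D}/C,\,C]$, and each twist is at most one full turn. Take two such points for which the logarithms of corresponding lengths have the same integer parts. By Minsky's product regions theorem \cite{Min}, they are a bounded distance apart. There are at most $\frac h2$ lengths, so there are at most $CD^{h/2}$ choices of integer parts. Finally, a finite index subgroup of $\Mod(S')$ lifts to $C_\sigma$.
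\end{proof}

In particular, $C_\sigma$ acts cocompactly on $\T^\sigma\cap\{\sys\ge e^{-D}\}$. The next lemma is where we use that $\sigma$ has order two.

\begin{lemma}\label{twists}
For $X\in\T^\sigma$, the set $W_\sigma(X)=\{a\in C_\sigma\mid d(X,aX)\le1\}$ has at least $G(X)/C$ elements.
\end{lemma}
\begin{proof}
The short curves on $X$ have disjoint hyperbolic collars, and the collar of $\alpha$ has modulus $M_\alpha\ge1/(C\,\Ext_X(\alpha))$. The $k$-th power of the Dehn twist about $\alpha$ is realized by an affine shear of this collar, with dilatation at most $e^{|k|/M_\alpha}$. Therefore a multitwist about the short curves moves $X$ by at most $1$ if its exponents satisfy $|k_\alpha|\le1/(C\,\Ext_X(\alpha))$.

The involution $\sigma$ permutes the short curves and preserves their extremal lengths. Since it preserves orientation, it commutes with the multitwist whenever $k_{\sigma\alpha}=k_\alpha$ for all $\alpha$. Different exponents give different elements of $\Gamma$. Each $\sigma$-orbit contains at most two curves, and $\Ext_X(\alpha)<1$ for short $\alpha$. Hence
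\begin{align*}
|W_\sigma(X)|\ge\frac1C\prod_{\text{orbits }\{\alpha,\sigma\alpha\}}\Ext_X(\alpha)^{-1}\ge\frac1C\prod_{\alpha\text{ short}}\Ext_X(\alpha)^{-1/2}\ge\frac{G(X)}{2C}.
\end{align*}
\end{proof}

Let $\mathcal K=\{\sys\ge\epsilon\}$ be the thick part, and choose $r_2$ so that $\mathcal K$ lies in the $r_2$-neighborhood of $\Gamma X_0$. We first count the ways in which a geodesic can travel from $\T^\sigma$ to $\mathcal K$. For an integer $j\ge0$, let $E_\sigma(j)$ be the set of cosets $C_\sigma\phi$ for which there are $X\in\T^\sigma$ and $Z\in\mathcal K\cap B_{r_2}(\phi X_0)$ such that
\begin{align*}
j\le d(X,Z)<j+1\quad\text{and}\quad [X,Z]\cap\mathcal K=\{Z\}.
\end{align*}

\begin{lemma}\label{entrances}
We have $|E_\sigma(j)|\le Ce^{(h-\frac12)j}$ for all $j\ge0$.
\end{lemma}
\begin{proof}
Let $\phi,X,Z$ be as in the definition. By \eqref{ext} we have $\sys(X)\ge e^{-D}$, where $D=2(j+1)+\log\frac1\epsilon$. After translating by $C_\sigma$, we may assume that $d(X,X')\le r_1$ for some $X'\in\N_\sigma(D)$. If $j=0$, proper discontinuity leaves only finitely many possibilities for $\phi$.

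Let $j\ge1$, so that $[X,Z]\subset\{\sys\le\epsilon\}$. For each $a\in W_\sigma(X')$, the segment $a[X,Z]$ joins $B_{r_1+1}(X')$ to $B_{r_2}(a\phi X_0)$. By Lemma \ref{twists}, the coset $C_\sigma\phi$ thus contains at least $G(X')/C$ of the elements counted in Theorem \ref{EMR} for the points $X',X_0$ and the length $j+1$. So each $X'$ accounts for at most $Ce^{(h-\frac34)j}$ cosets. There are at most $Cj^{h/2}$ choices of $X'$.
\end{proof}

\begin{proposition}\label{no escape}
Let $T\ge1$ and $u\ge1$.
\begin{enumerate}
\item The set $\PP(T)$ contains at most $Ce^{hT}$ double cosets.
\item At most $C\big(e^{-u/2}e^{hT}+e^{(h-\frac12)T}\big)$ of them satisfy
\begin{align*}
\min\{\sys(X_\gamma),\sys(Y_\gamma)\}<\epsilon e^{-2u}.
\end{align*}
\end{enumerate}
\end{proposition}
\begin{proof}
We divide the double cosets according to whether the segment $J_\gamma=[X_\gamma,\gamma Y_\gamma]$ meets $\mathcal K$.

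Suppose first that it does not. By Lemmas \ref{depth} and \ref{net}, we can choose the representative $\gamma$ so that $X_\gamma$ and $Y_\gamma$ are within $r_1$ of points $X\in\N_\sigma(2hT)$ and $Y\in\N_\tau(2hT)$. For $a\in W_\sigma(X)$ and $b\in W_\tau(Y)$, the segment $aJ_\gamma$ joins $B_{r_1+1}(X)$ to $B_{r_1+1}(a\gamma b^{-1}Y)$ inside $\{\sys\le\epsilon\}$. The map $(a,b)\mapsto a\gamma b^{-1}$ is at most $M$-to-one. By Lemma \ref{twists}, the double coset of $\gamma$ therefore contains at least $G(X)G(Y)/C$ of the elements counted in Theorem \ref{EMR}. So each pair $(X,Y)$ accounts for at most $Ce^{(h-\frac34)T}$ double cosets. In total there are at most
\begin{align*}
CT^he^{(h-\frac34)T}\le Ce^{(h-\frac12)T}
\end{align*}
double cosets of this kind.

Now suppose that $J_\gamma$ meets $\mathcal K$, first at $Z_1$ and last at $Z_2$. Let $j$ and $l$ be the integer parts of $d(X_\gamma,Z_1)$ and $d(Z_2,\gamma Y_\gamma)$, so that $j+l\le T$. Choose $\phi_1,\phi_2\in\Gamma$ with $Z_1\in B_{r_2}(\phi_1X_0)$ and $\gamma^{-1}Z_2\in B_{r_2}(\phi_2X_0)$, and put $\omega=\phi_1^{-1}\gamma\phi_2$. Then
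\begin{align*}
C_\sigma\phi_1\in E_\sigma(j),\qquad C_\tau\phi_2\in E_\tau(l),\qquad d(X_0,\omega X_0)\le T-j-l+2r_2 .
\end{align*}
Since $\gamma=\phi_1\omega\phi_2^{-1}$, the double coset of $\gamma$ is determined by these two cosets and by $\omega$. By Lemma \ref{entrances} and \eqref{lattice bound}, the number of double cosets with given $j$ and $l$ is at most
\begin{align*}
Ce^{(h-\frac12)(j+l)}\,e^{h(T-j-l)}=Ce^{hT}e^{-(j+l)/2}.
\end{align*}
Summing over all $j,l$ proves (1). Under the condition in (2), inequality \eqref{ext} gives $\max\{j,l\}\ge u-1$. Summing over these $j,l$ proves (2).
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{pairs} and Corollary \ref{main corollary}}\label{proof main}
Call an axis \emph{special} if some nontrivial element of $\Gamma$ fixes it pointwise, and \emph{ordinary} otherwise. A special axis may be reversed only by elements of order greater than two, so we treat these axes separately.

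\begin{lemma}\label{special}
For $R\ge2$, there are at most $Ce^{\frac{h-2}2R}$ special reciprocal closed geodesics of length at most $R$. They carry at most $CRe^{\frac{h-2}2R}$ conjugacy classes of pseudo-Anosov elements with $\ell\le R$. The same bound holds for classes of pairs of involutions whose product is such an element.
\end{lemma}
\begin{proof}
Up to conjugacy there are finitely many possibilities for the pointwise stabilizer $K\neq1$ of the axis, so fix one. The axis lies in $\T^K=\T(S_K)$, which has dimension $h'$ with $0<h'\le h-2$. The setwise stabilizer of the axis normalizes $K$, and its quotient by $K$ is an infinite dihedral group that acts faithfully on the axis. This quotient embeds in the group $\Gamma(S_K)$. Two adjacent reflections in it are involutions of $\Gamma(S_K)$, and their product translates the axis by at most $R$.

Apply Proposition \ref{no escape}(1) to the surface $S_K$, with $T=R/2$. It shows that these axes form at most $Ce^{h'R/2}$ orbits under $\Gamma(S_K)$. A finite index subgroup of $\Gamma(S_K)$ lifts to $\Gamma$, and the first claim follows. The other two claims follow from the first, because $|K|\le M$ and closed geodesics have length at least $\ell_0$.
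\end{proof}

\begin{proof}[Proof of Theorem \ref{pairs}]
The action of $C_\sigma$ on $\T^\sigma$ is properly discontinuous, so it has a cutoff function. This is a continuous function $\chi_\sigma\ge0$ with $\sum_{a\in C_\sigma}\chi_\sigma(aX)=1$ for all $X\in\T^\sigma$, whose support meets each closed invariant cocompact subset in a compact set. By Lemma \ref{full measure}, we have $b_\sigma(\chi_\sigma F)=\int F\,d\beta_\sigma$ for every $C_\sigma$-invariant Borel function $F\ge0$. Choose $\chi_\tau$ in the same way.

Let $F_1$ and $F_2$ be continuous functions with values in $[0,1]$ on $\T^\sigma/C_\sigma$ and $\T^\tau/C_\tau$. Unfolding gives
\begin{align}\label{unfold}
\sum_{\gamma\in\PP(T)}(\chi_\sigma F_1)(X_\gamma)\,(\chi_\tau F_2)(Y_\gamma)=\sum_{\gamma\in C_\sigma\backslash\PP(T)/C_\tau}\frac{F_1(X_\gamma)F_2(Y_\gamma)}{|C_\sigma\cap\gamma C_\tau\gamma^{-1}|}.
\end{align}
Call this number $\Sigma(T)$. Choose continuous $\Gamma$-invariant functions $\rho_u\colon\T\to[0,1]$, increasing in $u$, that equal $1$ where $\sys\ge\epsilon e^{-2u}$ and vanish where $\sys\le\epsilon e^{-2u-1}$. Let $\Sigma_u(T)$ be the sum \eqref{unfold} with $\rho_uF_1,\rho_uF_2$ in place of $F_1,F_2$.

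By Lemma \ref{net}, the functions $\chi_\sigma\rho_uF_1$ and $\chi_\tau\rho_uF_2$ have compact support. So Proposition \ref{compact count} gives
\begin{align*}
\lim_{T\to\infty}e^{-hT}\Sigma_u(T)=\kappa\int\rho_uF_1\,d\beta_\sigma\int\rho_uF_2\,d\beta_\tau .
\end{align*}
Take first $\tau=\sigma$ and $F_1=F_2=1$. By Proposition \ref{no escape}(1), the left side is bounded independently of $u$. Letting $u\to\infty$ shows that $b_\sigma<\infty$.

In general, Proposition \ref{no escape}(2) gives
\begin{align*}
0\le e^{-hT}\big(\Sigma(T)-\Sigma_u(T)\big)\le C\big(e^{-u/2}+e^{-T/2}\big).
\end{align*}
Let $T\to\infty$ and then $u\to\infty$. We obtain
\begin{align*}
\lim_{T\to\infty}e^{-hT}\Sigma(T)=\kappa\int F_1\,d\beta_\sigma\int F_2\,d\beta_\tau .
\end{align*}
The denominator in \eqref{unfold} is $1$ unless the axis of $\psi_\gamma$ is special. By Lemma \ref{special}, removing the denominators does not change the limit. With $R=2T$, the case $F_1=F_2=1$ is the counting statement, and the general case is the equidistribution statement.
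\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $Q(R)$ be the number of conjugacy classes of ordered pairs of involutions whose product is pseudo-Anosov with $\ell\le R$. Summing Theorem \ref{pairs} over $\sigma$ and $\tau$ gives $Q(R)\sim2C_Se^{\frac h2R}$.

Consider an ordinary reciprocal axis of length $\ell$. Its stabilizer is an infinite dihedral group, and the reflections in it are involutions of $\Gamma$. Their fixed points are spaced $\ell/2$ apart. Label these points by $\mathbb Z$, so that the stabilizer acts by the maps $x\mapsto\pm x+2y$ with $y\in\mathbb Z$. An ordered pair $(x,x')$ with $|x-x'|=j\ge1$ gives a product with translation length $j\ell$. Such pairs form exactly two orbits, distinguished by the parity of $x$. Two pairs with this axis are conjugate in $\Gamma$ only if they are conjugate in its stabilizer.

Let $N^\circ(R)$ count the ordinary reciprocal closed geodesics of length at most $R$. By the last paragraph and Lemma \ref{special},
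\begin{align}\label{powers}
Q(R)=2\sum_{j\ge1}N^\circ(R/j)+O\big(Re^{\frac{h-2}2R}\big).
\end{align}
We have $N^\circ(R)\le Q(R)\le Ce^{\frac h2R}$, and $N^\circ(R/j)=0$ for $j>R/\ell_0$. So the terms with $j\ge2$ contribute $O(Re^{\frac h4R})$. Hence $N^\circ(R)\sim C_Se^{\frac h2R}$, and by Lemma \ref{special} the same holds for $N(R)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{main corollary}]
Clearly (1) implies (2), and (2) implies (3). By \cite{CF}, a pseudo-Anosov element with property (3) has a power that is conjugate to its inverse, so its axis is reciprocal.

An ordinary reciprocal closed geodesic of length $\ell$ carries exactly one pseudo-Anosov conjugacy class of translation length $j\ell$ for each $j\ge1$, and this class has property (1). By Lemma \ref{special}, each of the three counts therefore equals $\sum_{j\ge1}N^\circ(R/j)+O(Re^{\frac{h-2}2R})$. This is asymptotic to $C_Se^{\frac h2R}$ by \eqref{powers}.
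\end{proof}

\begin{example}\label{torus}
Let $S=S_{1,1}$. Then $\Gamma=\mathrm{PSL}_2(\mathbb Z)$, the space $\ML$ is $\mathbb R^2/\pm1$ with Lebesgue measure, and $i(v,w)=|\det(v,w)|$. Up to conjugacy the only involution is the quarter turn $\sigma$. It generates its centralizer, and $I_\sigma(v)$ is the squared Euclidean norm of $v$. So $b_\sigma=\pi/4$.

The number of elements of $\Gamma$ with Euclidean norm at most $L$ is classically asymptotic to $3L^2$. By Proposition \ref{equidistribution} it is also asymptotic to $\kappa(\pi/2)^2L^2$. Thus $\kappa=12/\pi^2$ and
\begin{align*}
C_S=\frac12\cdot\frac{12}{\pi^2}\cdot\frac{\pi^2}{16}=\frac38 .
\end{align*}
An element of translation length $R$ has trace $e^R+e^{-R}$, so we recover Theorem \ref{Sarnak}.
\end{example}

\section{Proof of Theorem \ref{rational}}\label{proof rational}
We identify $b_\sigma$ with a volume of a space of quartic differentials. A \emph{quadrangulation} is a closed oriented surface glued from unit squares. Its \emph{profile} $\mathbf k$ lists the nonzero values of $(\text{valence}-4)$ at the vertices. The quartic differential $dz^4$ on the squares has zeros and poles of exactly these orders. The corresponding stratum of quartic differentials carries the Masur--Veech measure, which we normalize as the scaling limit of the counting measure on quadrangulations. Let $v(\mathbf k)$ be the measure of the part of the stratum where the area is at most $1$. It is finite, and it is the leading coefficient in the count of quadrangulations with profile $\mathbf k$ by number of squares \cite{Ngu, KN}.

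\begin{theorem}[Koziarz and Nguyen {\cite[Theorem 1.1]{KN}}]\label{KN}
Let $\mathbf k$ be a profile in genus $g'$ with $s$ entries, none of them divisible by $4$. Then $v(\mathbf k)\in\mathbb Q\,\pi^{2g'+s-2}$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{rational}]
Let $\sigma\in\Mod_g$ be an involution with $f$ fixed points on $S$. The number $f$ determines the conjugacy class of $\sigma$, and the quotient has genus $g'$, where $2g'-2=g-1-\frac f2$.

Let $U\subset U_\sigma$ be the open set of those $\lambda$ for which $q=q(\lambda,\sigma\lambda)$ has only simple zeros. It contains every maximal lamination in $U_\sigma$, so it has full measure. Let $\lambda\in U$ and $X=p_\sigma(\lambda)$. Since $\sigma^*q=-q$, every fixed point of $\sigma$ on $X$ is a zero of $q$, and $q^2$ descends to a quartic differential on $X/\sigma$ of area $I_\sigma(\lambda)/2$. This differential has $f$ cone points of angle $3\pi/2$ and $2g-2-\frac f2$ cone points of angle $3\pi$. So its profile $\mathbf k$ consists of $f$ entries $-1$ and $2g-2-\frac f2$ entries $2$. We find $2g'+s-2=3g-3$.

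The quartic differential just obtained is not the square of a quadratic differential. Conversely, take a quartic differential with profile $\mathbf k$ that is not a square. It becomes a square on a canonical connected double cover, branched at the $f$ points of odd order. The two square roots have simple zeros and are exchanged by the deck involution. We therefore obtain a homeomorphism from $U/C_\sigma$ onto the non-square part of the stratum.

This homeomorphism matches integral multicurves with quadrangulations. Indeed, let $\lambda\in U$ be integral. Then $q$ is the square-tiled surface dual to $\lambda\cup\sigma\lambda$. The tiling is determined by $q$ and its zeros, so it is $\sigma$-invariant. The fixed points of $\sigma$ are vertices, so the tiling descends to $X/\sigma$. Conversely, a quadrangulation lifts to a square-tiled surface, and its horizontal foliation is an integral multicurve. Both measures are scaling limits of these counting measures, so they agree. Keeping track of the factor $2$ in the area, we conclude that the non-square part of the stratum contributes $2^{3g-3}b_\sigma$ to $v(\mathbf k)$.

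If $f>0$, the profile has odd entries and the stratum contains no squares. Then $b_\sigma\in\mathbb Q\,\pi^{3g-3}$ by Theorem \ref{KN}. If $f=0$, the squares in the stratum come from the quadratic differentials with simple zeros in genus $g'=\frac{g+1}2$. Their contribution to $v(\mathbf k)$ is a rational multiple of the Masur--Veech volume of the principal stratum in genus $g'$. That volume lies in $\mathbb Q\,\pi^{6g'-6}=\mathbb Q\,\pi^{3g-3}$ by \cite{Mir08a, Mir08b}. So again $b_\sigma\in\mathbb Q\,\pi^{3g-3}$.

Finally, Mirzakhani \cite{Mir08a} showed that the integral described after Theorem \ref{RS} lies in $\mathbb Q\,\pi^{6g-6}$. Hence $\kappa\in\mathbb Q\,\pi^{-(6g-6)}$, and $C_S=\frac\kappa2(\sum_\sigma b_\sigma)^2$ is rational.
\end{proof}

\end{document}
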